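\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BG}{\mathbb G}
\newcommand{\BO}{\mathbb O}
\newcommand{\bO}{\mathbf O}
\newcommand{\bF}{\mathbf F}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\CW}{\mathcal W}
\newcommand{\sV}{\mathsf V}
\newcommand{\Gr}{\mathbf{Gr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\on}{\operatorname}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
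\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SOSp}{SOSp}
\DeclareMathOperator{\Heis}{Heis}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Gaiotto conjecture for $\Rep_q(\SOSp(2n+1|2n))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Gaiotto's conjecture for the quantum supergroup $U_q(\osp(2n+1|2n))$, for every $n\geq1$ and every $q$ that is not a root of unity. Its finite dimensional representations are identified, as a braided tensor category, with twisted $\Sp(2n,\BC[\![t]\!])$-equivariant $D$-modules on the affine Grassmannian of $\Sp_{2n}$ coupled to the Weil representation. The equivalence extends to derived categories. This case is of non-cotangent type: its geometric side admits no polarization.
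\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Reminder on \cite{bft}}\label{reminder}
Let $\bO=\BC[\![t]\!]$ and $\bF=\BC(\!(t)\!)$. Braverman, Finkelberg and Travkin \cite{bft} describe the $\SO(N-1,\bO)$-equivariant perverse sheaves on the affine Grassmannian of $\SO_N$. They are the representations of a degenerate form of $\SOSp(2n|2n)$ or $\SOSp(2n|2n-2)$, in which any two odd elements have zero bracket. Behind this theorem stands a conjecture of D.~Gaiotto: twisting by an irrational power of the determinant line bundle should produce the nondegenerate quantum supergroup.

The sequel \cite{bft2} turns to $\SOSp(2n+1|2n)$. Let $\sV=\BC^{2n}$ be a symplectic space, $G=\Sp(\sV)$, and $\Gr=G(\bF)/G(\bO)$. Let $\CW$ be the Weyl algebra of $\sV_\bF$ for the form $\omega(u,u')=\on{Res}\langle u,u'\rangle dt$. For $\kappa\in\BC$ put
\[
D_\kappa=\big(D\text{-mod}_\kappa(\Gr)\otimes\CW\text{-mod}\big)^{G(\bO),\on{lc}}.
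\]
Here the $D$-modules are twisted by the $\kappa$-th power of the determinant line bundle, and lc stands for locally compact objects. Let $\CC_\kappa$ be the heart of $D_\kappa$. In \cite{bft2}, $\CC_{1/2}$ is identified with the representations of the degenerate form of $\SOSp(2n+1|2n)$. The quantum version is stated there as a conjecture.

\subsection{The quantum equivalence}
We prove this conjecture. Let $\kappa\notin\BQ$ and $q=\exp\big(2\pi\sqrt{-1}(\kappa-\frac12)\big)$. Theorem~\ref{main} gives an equivalence
\[
\Xi\colon D_\kappa\xrightarrow{\ \sim\ }D^b\Rep_q(\SOSp(2n+1|2n))
\]
with the following properties.

(i) $\Xi$ is $t$-exact, and takes the IC-module of an orbit to the irreducible representation with the corresponding highest weight.

(ii) On the hearts, $\Xi$ is a braided monoidal equivalence for the fusion product and the tensor product.

\subsection{Earlier work}
The conjecture is known for $\GL(N-1|N)$ and transcendental $q$ \cite{bft3}. It is noted there that the same method applies to the two series of \cite{bft}. For generic $q$ it is also known for $\GL(M|N)$ \cite{ty} and $F(4)$ \cite{fty}. Travkin and Yang \cite{ty2} recently proved an Iwahori version, which includes roots of unity.

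All these results are of \emph{cotangent type} in the terminology of \cite{ty2}, and the non-cotangent type is left there for future work. To our knowledge, Theorem~\ref{main} is the first case of that type, apart from $\osp(1|2n)$, where the conjecture is a form of the Fundamental Local Equivalence. It also covers algebraic values of $q$.

\subsection{The method}
The proofs just quoted pass through zastava spaces and factorizable sheaves. We use neither. We show that $\Rep_q(\SOSp(2n+1|2n))$ is determined by a short list of properties, mostly statements in the Grothendieck ring (Theorem~\ref{recognition}). Rigidity is not on the list. On the geometric side, the twist is the monodromy of loop rotation, and the Grothendieck ring is computed by Euler characteristics, which do not depend on $\kappa$.

The link between the two categories is the Kauffman skein category. Sufficiently generic simple objects turn out to be projective, and every morphism out of a projective summand of a tensor power is a linear combination of tangles.

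Theorem~\ref{recognition} is a non-semisimple relative of the theorem of Tuba and Wenzl \cite{tw}. The idea of starting from the tautological object appears in \cite{bft3}, where it is attributed to P.~Etingof and combined with the work of Coulembier \cite{c}. Our path calculations are of the kind made in \cite{lr,wy}. The rigidity of the tautological object is an elementary instance of the phenomenon studied in \cite{ep}. The construction of the associativity constraint is close to Nadler's criterion for commuting nearby cycles \cite{n}.

\section{A geometric realization of $\Rep_q(\SOSp(2n+1|2n))$}

\subsection{Weights}\label{weights}
Let $\Lambda$ be the lattice with orthogonal basis
\[
(e_1,\dots,e_{2n})=(\eps_1,\delta_1,\dots,\eps_n,\delta_n),\qquad(\eps_i,\eps_i)=1=-(\delta_i,\delta_i).
\]
We write $\lambda=\sum\lambda_je_j=\sum(\mu_i\eps_i+\nu_i\delta_i)$, or $\lambda=(\mu,\nu)$. The \emph{size} of $\lambda$ is $|\lambda|=\sum\lambda_j$. We use the mixed Borel subalgebra of $\osp(2n+1|2n)$, with simple roots $\alpha_j=e_j-e_{j+1}$ for $j<2n$ and $\alpha_{2n}=e_{2n}$. Then $\rho=\frac12\sum(\delta_i-\eps_i)$, and
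\[
c(\lambda):=(\lambda,\lambda+2\rho)=\sum_i(\mu_i^2-\mu_i)-\sum_i(\nu_i^2+\nu_i)\in2\BZ.
\]

Let $W$ be the Weyl group of $\SO_{2n+1}\times\Sp_{2n}$. The set $\Lambda^+$ of dominant weights consists of pairs of partitions. Let $\Lambda^h\subset\Lambda^+$ consist of the pairs such that, for some $k\leq n$,
\[
\mu_1>\dots>\mu_k>0,\qquad\nu_1>\dots>\nu_k\geq0,\qquad\mu_i=\nu_i=0\ \text{ for }i>k.
\]
Equivalently, for $j<2n$ the equality $\lambda_j=\lambda_{j+2}$ forces $\lambda_j=\lambda_{j+1}=0$, where $\lambda_{2n+1}=0$.

We view $\lambda\in\Lambda^h$ as the Young diagram with arms $\mu_i-1$ and legs $\nu_i$. It has $|\lambda|$ boxes, and $c(\lambda)$ is twice the sum of their contents.

Fix $K\geq10$. A weight $\gamma\in\Lambda^+$ is \emph{generic} if
\[
\gamma_j\geq K(1+\gamma_{j+1}+\dots+\gamma_{2n})^2\quad\text{for all }j.
\]
Put $A=\{0,\pm e_1,\dots,\pm e_{2n}\}$. We call $\gamma$ \emph{$s$-generic} if $\gamma+a_1+\dots+a_s$ is generic for all $a_i\in A$. Such weights exist for every $s$. ``Sufficiently generic'' means $s$-generic for large $s$.

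\begin{lem}\label{isolation}
\textup{(a)} If $\gamma$ is generic, $\lambda\in\Lambda^+$, $|\lambda|\leq|\gamma|$ and $c(\lambda)=c(\gamma)$, then $\lambda=\gamma$. In particular, $c$ is injective on generic weights.

\textup{(b)} Any two $1$-generic weights are joined by a chain of $1$-generic weights with steps in $A$.
\end{lem}

\begin{proof}
(a) Let $i$ be the first index with $\lambda_i\ne\gamma_i$. Put $m=\gamma_i$ and $S=\sum_{j>i}\gamma_j$. Put $\psi_j(x)=x^2+(-1)^jx$ and $c_i(\lambda)=\sum_{j\geq i}(-1)^{j-i}\psi_j(\lambda_j)$. Then $c_i(\lambda)=c_i(\gamma)$, and this number is within $S(S+1)$ of $\psi_i(m)$.

If $\lambda_i>m$, then $\sum_{j>i}\lambda_j\leq S$, so $c_i(\lambda)\geq\psi_i(m)+2m-S(S+1)$. If $\lambda_i<m$, then $\lambda_i,\lambda_{i+2},\dots$ are at most $m-1$ and add up to at most $m+S$. By convexity,
\[
c_i(\lambda)\leq\psi_i(m-1)+\psi_i(S+1)\leq\psi_i(m)-2(m-1)+(S+1)(S+2).
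\]
Both cases contradict $m\geq10(S+1)^2$.

(b) Choose a $1$-generic weight whose coordinates exceed those of both given weights. Reach it from either of them by raising the first coordinate, then the second, and so on.
\end{proof}

\subsection{The quantum supergroup}\label{quantum}
Let $q\in\BC^\times$ be not a root of unity. Let $U_q$ be the quantum superalgebra of \cite{y} for the above simple roots. Its positive part is the Nichols algebra of the braiding $(-q^{(\alpha_i,\alpha_j)})$.

We write $\Rep_q=\Rep_q(\SOSp(2n+1|2n))$ for the category of finite dimensional $\Lambda$-graded $U_q$-modules in which $K_\alpha$ acts in weight $\lambda$ by $q^{(\alpha,\lambda)}$, and this weight space has parity $\sum\nu_i$. Allowing all parities amounts to tensoring with super vector spaces, which may be done on both sides of Theorem~\ref{main}. We denote by $V_\lambda$ the irreducible module with highest weight $\lambda$. The tautological module $V_{\eps_1}$ has the weights $A$, each with multiplicity one.

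We use three standard facts \cite{y,aay,h}.
\begin{itemize}
\item[(Q1)] The Verma module with highest weight $\lambda$ has the classical character $e^\lambda/R$. Here $R=\prod(1-e^{-\alpha})/\prod(1+e^{-\alpha'})$, where $\alpha$ runs over the even and $\alpha'$ over the odd positive roots.
\item[(Q2)] The $R$-matrix makes $\Rep_q$ a braided category. The quantum Casimir gives a twist $\theta$, which acts by $q^{c(\lambda)}$ on any module of highest weight $\lambda$.
\item[(Q3)] The characters of objects of $\Rep_q$ are $W$-invariant.
\end{itemize}
By a twist we mean a natural automorphism $\theta$ of the identity with $\theta_{Z\otimes Z'}=\beta_{Z',Z}\beta_{Z,Z'}(\theta_Z\otimes\theta_{Z'})$, where $\beta$ is the braiding.

\subsection{The main theorem}
The irreducible objects $\IC_\lambda\in\CC_\kappa$ are defined in \S\ref{orbits}, and the fusion product $\star$ is recalled in \S\ref{fusion}.

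\begin{thm}\label{main}
Let $\kappa\notin\BQ$ and $q=-\exp(2\pi\sqrt{-1}\kappa)$.

\textup{(a)} Fusion makes $\CC_\kappa$ a braided monoidal category, and there is a braided monoidal equivalence $\Xi\colon\CC_\kappa\to\Rep_q$.

\textup{(b)} $\Xi$ takes $\IC_\lambda$ to $V_\lambda$ for all $\lambda\in\Lambda^h$, and takes the monodromy of loop rotation to the twist.

\textup{(c)} The realization functor $D^b(\CC_\kappa)\to D_\kappa$ is an equivalence. Hence $\Xi$ extends to a $t$-exact equivalence $D_\kappa\simeq D^b\Rep_q$.
\end{thm}

We deduce it from the following characterization of $\Rep_q$.

\begin{thm}\label{recognition}
Let $\CA$ be a $\BC$-linear abelian category with objects of finite length and finite dimensional $\Hom$ spaces. Let it carry a braided monoidal structure, bilinear and exact in each variable, and a twist $\theta$. Assume the following, for some $K\geq10$ and some $q$ that is not a root of unity.
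\begin{itemize}
\item[(R1)] The simple objects $S_\lambda$ are indexed by $\Lambda^h$, with $S_0=\one$. They have no self-extensions, and $\theta$ acts on $S_\lambda$ by $q^{c(\lambda)}$.
\item[(R2)] Put $V=S_{\eps_1}$. The composition factors $S_\lambda$ of $V^{\otimes r}$ have $|\lambda|\leq r$, and all those with $|\lambda|=r$ occur.
\item[(R3)] $[V\otimes V]=[S_{2\eps_1}]+[S_{\eps_1+\delta_1}]+[\one]$, and the braiding acts on $S_{2\eps_1}$ by $q$.
\item[(R4)] $[V\otimes S_\gamma]=\sum_{a\in A}[S_{\gamma+a}]$ for every $1$-generic $\gamma$.
\end{itemize}
Then there is a braided monoidal equivalence $\CA\simeq\Rep_q$ that preserves $\theta$ and takes $V$ to $V_{\eps_1}$.
\end{thm}

We check (R1)--(R4) for $\CC_\kappa$ in \S\S\ref{orbits}--\ref{taut} and for $\Rep_q$ in \S\ref{check}. Theorem~\ref{recognition} is proved in \S\S\ref{skein}--\ref{comparison}, and Theorem~\ref{main} in \S\ref{end}.

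For a standard tableau $T$ of shape $\lambda\in\Lambda^h$ we define a summand $N_T$ of $V^{\otimes|\lambda|}$ inductively. Let $T'$ be $T$ without its last box. Then $N_T$ is the generalized $q^{c(\lambda)}$-eigenspace of $\theta$ on $V\otimes N_{T'}$, and $N_\varnothing=\one$.

\subsection{Relevant orbits}\label{orbits}
We view $\Gr$ as the space of self-dual lattices $L\subset\sV_\bF$, with base point $L_0=\sV_\bO$. Put $M_L=(L+L_0)/L_0=L/(L\cap L_0)$. The determinant line is
\[
\CD_L=\det M_L\otimes\det\big(L_0/(L\cap L_0)\big)^{-1}=(\det M_L)^{\otimes2}.
\]
Fix a symplectic basis $u_i,u_i^*$ of $\sV$. For $\sigma\in\BZ^n$, the element $t^\sigma$ multiplies $u_i$ by $t^{\sigma_i}$ and $u_i^*$ by $t^{-\sigma_i}$.

Let $\Heis=\sV_\bF\times\BG_a$ be the Heisenberg group of $\omega$. Each $L\in\Gr$ is a subgroup of it. Consider the $\BG_a$-torsor
\[
\wt Y=\Gr\times\Heis/L_0\longrightarrow Y=\Gr\times\sV_\bF/L_0.
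\]
By \cite[\S2.2]{bft2}, $D_\kappa$ consists of twisted $G(\bO)$-equivariant $D$-modules on $\wt Y$ that transform under $\BG_a$ by the exponential character. A point of $Y$ is \emph{relevant} if its stabilizer acts trivially on the fiber of $\wt Y$. The relevant orbits were classified in \cite{bft2}. We need the following form of the classification.

\begin{lem}\label{relevant}
\textup{(a)} A point $(L,v)$ is relevant if and only if $v\in M_L$. The relevant orbits $\BO_\lambda$ are indexed by $\lambda=(\mu,\nu)\in\Lambda^+$, with representatives $L=t^{-\mu-\nu}L_0$, $v=\sum t^{-\mu_i}u_i$. We have $\dim M_L=|\lambda|$ and $\dim\BO_\lambda\equiv|\mu|\pmod2$.

\textup{(b)} The stabilizer of such a point is connected. It acts trivially on $\CD_L$ if and only if $\lambda\in\Lambda^h$. It is pro-unipotent if $\lambda\in\Lambda^h$ and $\mu_n>0$.
\end{lem}

\begin{proof}
(a) If $v\in M_L$, lift it to $\tilde v\in L$. The point $(\tilde v,0)L_0\in\Heis/L_0$ does not depend on the lift. This gives an equivariant \emph{canonical section} of $\wt Y$ over these points.

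Let $L=t^{-\sigma}L_0$ and $v\notin M_L$, and lift $v$ to $\tilde v\in\sV_\bF$. For some basis vector $w$, the pole order $N$ of $\langle w,\tilde v\rangle$ exceeds both $0$ and the number $d$ defined by $\langle w,L\rangle=t^{-d}\bO$. The operator $\xi=t^{2N-1}\langle w,\cdot\rangle w$ preserves $L_0$ and $L$. It satisfies $\xi\tilde v\in L_0$ and $\omega(\xi\tilde v,\tilde v)\neq0$. So the point is not relevant.

The stabilizer of $L$ in $G(\bO)$ surjects onto $\Aut_\bO(M_L)$. The kernel is an extension of $\Sp_{2m}$ by a pro-unipotent group, where $m$ is the number of zero parts of $\sigma$. So the relevant orbits correspond to the isomorphism classes of pairs $(M,v)$, where $M$ is a torsion module with at most $n$ generators. These are classified by bipartitions as stated \cite{ah}. The orbit of $v$ in $M$ has dimension $|\mu|$, and the $G(\bO)$-orbits in $\Gr$ have even dimension.

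(b) The group $\Aut(M,v)$ is open in an affine space, so it is connected. Write $M=\bigoplus M_i$ with $M_i=t^{-\mu_i-\nu_i}\bO/\bO$. If $\lambda\notin\Lambda^h$, there is $i$ with $M_i\ne0$ such that $\mu_i=\mu_{i+1}$ or $\nu_{i-1}=\nu_i$. An automorphism then makes the $i$-th coordinate of $v$ vanish. The dilations of $M_i$ fix the new vector and act nontrivially on $\CD_L$.

If $\lambda\in\Lambda^h$, the nonzero $M_i$ have distinct lengths, and no map $M_j\to M_i$ with $j\ne i$ affects the leading term of the $i$-th coordinate of $v$. So $\Aut(M,v)$ is unipotent.
\end{proof}

The last argument also gives the following.
\begin{equation}\label{torus}
\parbox{0.82\textwidth}{For $\lambda\in\Lambda^h$, the orbit of $v$ consists of the vectors whose $i$-th coordinate has pole order exactly $\mu_i$. The diagonal automorphisms of $M$ act transitively on it.}
\end{equation}

For $\kappa\notin\BQ$, the orbit $\BO_\lambda$ carries an irreducible equivariant twisted module exactly when $\lambda\in\Lambda^h$, and this module is unique. For $\kappa\in\{0,\frac12\}$ the same holds for all $\lambda\in\Lambda^+$. Let $\IC_\lambda$ be its intermediate extension.

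Only finitely many relevant orbits lie over a Schubert variety, so the objects of $\CC_\kappa$ have finite length. The $\IC_\lambda$ have no self-extensions, because the stabilizers are connected. If $\BO_{\lambda'}$ lies in the closure of $\BO_\lambda$, then $|\lambda'|\leq|\lambda|$.

\subsection{The Kirillov model and loop rotation}\label{kirillov}
We pass to constructible sheaves by a standard device, cf.\ \cite{gl}. Let $H\subset\on{GSp}(\sV,\bO)$ be the group of similitudes with constant multiplier. It acts on $\wt Y$ and on $\CD$, and rescales $\BG_a$.

The Fourier transform along $\BG_a$ spreads $D$-modules on $\wt Y$ over the dual line, with coordinate $\tau$. The modules supported at $\tau=0$ are those pulled back from $Y$, and we call them \emph{negligible}. The group $H$ is transitive on $\{\tau\neq0\}$, with stabilizer $G(\bO)$. Hence $D_\kappa$ is the quotient of the $H$-equivariant category by the negligible objects.

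This quotient is generated by extensions from the relevant orbits, which have regular holonomic representatives. The projector killing the negligible objects is a convolution along $\BG_a$ with a regular module, so it preserves regularity. By the Riemann--Hilbert correspondence, $D_\kappa$ is the category of $H$-equivariant constructible complexes on $\wt Y\times_\Gr\CD^\times$, with monodromy
\[
p=\exp(2\pi\sqrt{-1}\kappa)
\]
along the fibers of the punctured bundle $\CD^\times$, modulo negligible complexes.

Loop rotation preserves the $H$-orbits over the relevant points. Its monodromy is therefore an automorphism $\theta$ of the identity functor of $D_\kappa$. We direct loop rotation, and the braiding with it, so that the next lemma holds as written. The opposite convention replaces $q$ by $q^{-1}$.

\begin{lem}\label{twist}
On the restriction of any object to $\BO_\lambda$, $\theta$ has the single eigenvalue $p^{c(\lambda)}$. Hence, for $\kappa\notin\BQ$, the stalks and costalks of $\IC_\lambda$ vanish on $\BO_{\lambda'}$ unless $c(\lambda')=c(\lambda)$. For generic $\lambda$, the module $\IC_\lambda$ is a clean extension from its orbit.
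\end{lem}

\begin{proof}
Compose $t\mapsto at$ with the element $u_i\mapsto a^{\mu_i}u_i$, $u_i^*\mapsto a^{1-\mu_i}u_i^*$ of $H$. The result preserves $\omega$. It fixes the representative of Lemma~\ref{relevant} and the whole fiber of $\wt Y$ over it. Its weight on $\CD_L$ is
\[
2\sum_i\sum_{j=1}^{\mu_i+\nu_i}(\mu_i-j)=c(\lambda).
\]
The last assertion follows from Lemma~\ref{isolation}(a).
\end{proof}

\subsection{Fusion}\label{fusion}
Let $\wt Y_k\to\BC^k$ be the Beilinson--Drinfeld version of $\wt Y$, where $\omega$ is the sum of the residues at $k$ points. Over distinct points its fiber is the quotient of $\wt Y^k$ that adds the central coordinates.

We write $\CF_1\boxtimes\dots\boxtimes\CF_k$ for the external product pushed forward along this addition. At $\tau=1$ it is the ordinary external product of $D$-modules. So, modulo negligible objects, it is $t$-exact and commutes with nearby cycles in each factor.

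The fusion $\CF_1\star\CF_2$ is the complex of nearby cycles of $\CF_1\boxtimes\CF_2$ along the diagonal, with all monodromy eigenvalues included. The $V$-filtration commutes with the Fourier transform, so this is the fusion of \cite[\S2.3]{bft2}. It is $t$-exact in each variable, and $\IC_0$ is a unit for it.

\begin{prop}\label{braided}
For every $\kappa$, fusion is a braided monoidal structure on $D_\kappa$, and $\theta$ is a twist.
\end{prop}

\begin{proof}
Let $C_k$ be the Fulton--MacPherson compactification of the space of $k$ distinct points in $\BC$, modulo translations and positive dilations. The manifold with corners $B=[0,\infty)\times C_k$ maps to $\BC^k$, with $\{0\}\times C_k$ going to $0$. Let $\CG$ be the $*$-extension of $\CF_1\boxtimes\dots\boxtimes\CF_k$ from the interior of $B$. We claim that, modulo negligible objects:
\begin{enumerate}
\item the fibers $\CG_b$ are locally constant in $b\in\{0\}\times C_k$;
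\item at points of $\{0\}\times C_k$, the restriction of $\CG$ to a closed face of $B$ is the $*$-extension of its restriction to the interior of that face.
\end{enumerate}
By (2) and factorization, the fibers over the boundary of $C_k$ are the iterated fusions. By (1), paths in $C_k$ give isomorphisms between them that depend only on the homotopy class. The fundamental groupoids of the $C_k$ form the operad of parenthesized braids. So we obtain associativity and braiding constraints satisfying the pentagon and hexagon axioms. Loop rotation acts on $\wt Y_2$ and turns the two points once around each other, which shows that $\theta$ is a twist.

It remains to prove the claim. The sheaves are supported on an invariant subscheme of finite type. Embed it locally and $\BG_a$-equivariantly in $Z\times\BC^k$, with $Z$ smooth. Let $\Sigma\subset T^*Z\times\BC^k$ be the set of covectors, at points of the subscheme, that annihilate the tangent spaces to the orbits. Here the acting group is the Beilinson--Drinfeld version of $H$, times the dilations of $\CD$. It acts through a smooth group scheme over $\BC^k$, so $\Sigma$ is closed. It contains the relative microsupport of every equivariant complex.

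Let $\tau$ now denote the value of a covector on the generator of $\BG_a$. The orbits over irrelevant points are $\BG_a$-stable. So the part of the fiber $\Sigma_0$ with $\tau\neq0$ lies in a finite union of conormal bundles.

Call a compactly supported $\mathbb R$-constructible sheaf $J$ on $Z$ a \emph{test sheaf} if its microsupport meets $\Sigma_0$ only in the zero section. The same then holds for the nearby fibers of $\Sigma$. Let $\Phi_J(\CG)$ be the direct image to $B$ of $R\mathcal Hom(J,\CG)$.

The functor $\Phi_J$ commutes with $*$-extensions. Near $\{0\}\times C_k$ it also commutes with restrictions, because there $R\mathcal Hom(J,\CG)=R\mathcal Hom(J,\BC)\otimes\CG$ by \cite[Proposition 5.4.14]{ks}. Over the interior of $B$ the family is locally trivial, so the microsupport estimates of \cite[\S5.4]{ks} make $\Phi_J(\CG)$ locally constant there. Its $*$-extension across the corners is then locally constant too. Thus the comparison maps in (1) and (2) become isomorphisms after applying $\on{RHom}(J,-)$ for any test sheaf $J$.

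Finally, let $\mathcal N$ be an equivariant complex on the fiber over $0$ that is not negligible. We find a test sheaf with $\on{RHom}(J,\mathcal N)\neq0$. By involutivity, the microsupport of $\mathcal N$ contains a covector $(y,\xi)$ with $\tau\neq0$, near which $\Sigma_0$ is the conormal bundle of a submanifold. Choose a real function $\phi$ with $\phi(y)=0$ and $d\phi(y)=\xi$, whose restriction to this submanifold is Morse at $y$. Choose a semialgebraic bump function $\varrho$ with small support, equal to $1$ near $y$.

For small $\eta>0$ and $|s|\leq\eta$, the covector $d(\phi-s\varrho)$ lies in $\Sigma_0$ only at $y$. So the constant sheaf $J$ on $\{-\eta\varrho\leq\phi<\eta\varrho\}$ is a test sheaf; it is a lens in the sense of \cite{gu}. By the microlocal Morse lemma, $\on{RHom}(J,\mathcal N)$ is the microlocal stalk at $(y,\xi)$, which is nonzero.
\end{proof}

\subsection{The Grothendieck ring}\label{groth}
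Let $\CK$ be the group of $H$-invariant constructible functions on $\wt Y$, with support of finite type, modulo the $\BG_a$-invariant ones. Each class has a unique representative supported on the canonical section. So an element of $\CK$ is a finitely supported function $f(M,v)$ on isomorphism classes of pairs.

Let $\Delta_\lambda$ be $(-1)^{|\mu|}$ times the characteristic function of the class $\lambda$, and write $f=\sum\chi_\lambda(f)\Delta_\lambda$. Euler characteristics of stalks give a map $K_0(\CC_\kappa)\to\CK$. It is unitriangular, hence injective, and it is bijective for $\kappa\in\{0,\frac12\}$.

External products, direct images and nearby cycles act on constructible functions by formulas that do not involve $p$. Hence $\CK$ has one commutative ring structure for which all these maps are ring homomorphisms.

Integrals below are taken with respect to the Euler characteristic with compact support. Call two lattices \emph{adjacent}, $L\sim L'$, if $\dim L/(L\cap L')=1$. Define the Fourier transform of a conic function on a vector space $M$ by
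\[
\hat f(\xi)=(-1)^{\dim M}\Big(\int_{\xi=0}f-\int_{\xi=1}f\Big).
\]
It takes $[N]:=(-1)^{\dim N}1_N$ to $[N^\perp]$, for any subspace $N$.

\begin{lem}\label{hecke}
\textup{(a)} Put $h=\Delta_{\delta_1}$. Then $(hf)(L,\tilde v)=\int_{L'\sim L}f(L',\tilde v)$ for $(L,\tilde v)\in\wt Y$.

\textup{(b)} The Fourier transform on each module $M\simeq M^*$ defines a ring involution $\iota$ of $\CK$.
\end{lem}

\begin{proof}
(a) This is Drinfeld's argument. Consider the family of $(L',\tilde v)$ at the first point, together with a modification $L$ of $L'$ at the second point. The function $f(L',\tilde v)1_{L\sim L'}$ is locally constant along the base. Forgetting $L'$ is proper, and is an isomorphism off the diagonal. So it commutes with nearby cycles.

(b) In \cite[\S2.1.3]{bft2} both $D_{1/2}$ and $D_0$ are identified with
\[
\big(D\text{-mod}(\Gr)\otimes D\text{-mod}_{1/2}(\Gr)\otimes\CW\text{-mod}\big)^{G(\bF)},
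\]
by fixing one lattice or the other. The resulting equivalence is defined for moving points, factorizes, and is linear over $D$-modules on $\BC^k$. So it commutes with nearby cycles and induces a ring automorphism of $\CK$.

It also commutes with restriction to pairs $(L_0,L)$ in a given relative position. For such a pair our objects are modules over the Weyl algebra of
\[
(L+L_0)/(L\cap L_0)=M_L\oplus M_L^*.
\]
The equivalence exchanges the two polarizations of this space, so it is the Fourier transform.
\end{proof}

Put $h'=\iota h$. This is the function equal to $-1$ on the one-dimensional module, so $h+h'=\Delta_{\eps_1}$.

\begin{lem}\label{deep}
If $K$ is large enough in terms of $n$, then $(h+h')\Delta_\gamma=\sum_{a\in A\smallsetminus0}\Delta_{\gamma+a}$ for every $1$-generic $\gamma$.
\end{lem}

\begin{proof}
Let $(\mu,\nu)\in\Lambda^+$ be such that $\nu_n$ and all $\nu_i-\nu_{i+1}$ are large. Use $G(\bF)$ to move the base lattice. Then the canonical point over $\BO_{(\mu,\nu)}$ is represented by the base lattice $t^\mu L_0$, the lattice $L=t^{-\nu}L_0$, and the element $(v_0,0)\in\Heis$, where $v_0=\sum u_i$.

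By the Iwasawa decomposition, a lattice adjacent to $L$ has the form $t^{-\nu}gt^{-\eta}L_0$. Here $g$ lies in a fixed bounded subset of the negative unipotent group $U^-(\bF)$, and $\eta$ is $0$ or plus or minus a basis vector. The lattices with a given $\eta$ form a set whose Euler characteristic is its number of torus fixed points. This number is $0$ for $\eta=0$ and $1$ otherwise.

The element $g'=t^{-\nu}gt^\nu$ lies in $U^-(t\bO)$, so it preserves $t^\mu L_0$. We have $g'^{-1}v_0=v'+w$, where $v'$ is a combination of the $u_i$ with unit coefficients and $w\in\bigoplus\bO u_i^*\subset t^\mu L_0$. Also $\omega(v',w)=0$. So $g'^{-1}$ moves the new point to the canonical point of type $(\mu,\nu+\eta)$.

Adjacency is symmetric, so this computation also bounds the support of $h\Delta_{(\mu,\nu)}$. We get
\[
h\Delta_{(\mu,\nu)}=\sum_i\big(\Delta_{(\mu,\nu)+\delta_i}+\Delta_{(\mu,\nu)-\delta_i}\big).
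\]

Now let $(\mu,\nu)\in\Lambda^h$ with $\mu_n>0$. By \eqref{torus}, $\Delta_{(\mu,\nu)}$ is the product over $i$ of the functions $[N_{\mu_i}]+[N_{\mu_i-1}]$, where $N_j\subset M_i$ is the submodule of length $j$. Therefore $\iota\Delta_{(\mu,\nu)}=\Delta_{(\nu+1,\mu-1)}$, where $1$ is added to or subtracted from every part. Applying $\iota$ to the formula for $h$ gives the same formula for $h'$, with $\eps_i$ in place of $\delta_i$.
\end{proof}

From now on $K$ is chosen as in this lemma.

\begin{lem}\label{top}
Let $f$ be a combination of the $\Delta_\lambda$ with $\lambda\in\Lambda^h$ and $|\lambda|<r$. Then $(h+h')f$ is supported in size at most $r$. For $\lambda\in\Lambda^h$ of size $r$,
\[
\chi_\lambda\big((h+h')f\big)=\sum\chi_{\lambda'}(f),
\]
where $\lambda'$ runs over the diagrams obtained from $\lambda$ by removing a box.
\end{lem}

\begin{proof}
Adjacency changes $\dim M_L$ by at most one, and $\iota$ preserves it. This gives the first assertion.

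Let $M=M_L$ have length $r$. The lattices $L'\sim L$ with $\dim M_{L'}=r-1$ correspond to the submodules $M'\subset M$ of colength one, by $L'/(L\cap L_0)=M'\oplus M'^\perp$. For $v\in M'$ the canonical sections for $L$ and $L'$ agree. This gives the first formula below, and the Fourier transform gives the second:
\[
(hf)(M,v)=\int_{M'\ni v}f(M',v),\qquad(h'f)(M,v)=-\int_\ell f(M/\ell,v).
\]
Here $\ell$ runs over the submodules of length one. These are the operators of the mirabolic Hall bimodule \cite{fgt}.

Let $(M,v)$ have type $\lambda\in\Lambda^h$. The nonzero $M_i$ have distinct lengths. So each $\Aut(M)$-orbit of submodules $M'$, or $\ell$, is an affine space containing exactly one coordinate submodule. By \eqref{torus}, $\Aut(M,v)$ is transitive on each such orbit. Hence only the coordinate submodules need to be counted.

The $i$-th one gives the type $\lambda-\delta_i$ in the first integral, provided $\nu_i>0$. It gives the type $\lambda-\eps_i$ in the second. Among these types, the elements of $\Lambda^h$ are the diagrams $\lambda'$.
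\end{proof}

\subsection{The tautological object}\label{taut}
Now let $\kappa\notin\BQ$ and $E=\IC_{\eps_1}$.

\begin{lem}\label{classE}
$[E]=h+h'+1$.
\end{lem}

\begin{proof}
We must show that the stalk of $E$ at the base point has Euler characteristic $1$. Near this point the support of $E$ lies over the lattices $L_w=(1+t^{-1}\langle w,\cdot\rangle w)L_0$, $w\in\sV/\pm1$. The orbit $\BO_{\eps_1}$ consists of the points $(L_w,t^{-1}aw)$ with $aw\neq0$, where $(w,a)$ is identified with $(-w,-a)$.

Trivialize $\wt Y$ and $\CD$ by means of the complement $t^{-1}\sV[t^{-1}]$ to $L_0$. Put $b=a^2$. Then the canonical section is $\pm b/2$, and the invariant section $v^{\otimes2}$ of $\CD$ is $\pm b$. So $E$ is the intermediate extension of $b^{\pm\kappa}e^{\pm b/2}$.

As a module on the $a$-line $\BG_m\subset\mathbb P^1$, this is clean at both $0$ and $\infty$. The map $(w,a)\mapsto(w,aw)$ extends to a proper small map from the total space of $\sV\otimes\mathcal O_{\mathbb P^1}(-1)$ to $\sV\times\sV$. Taking the direct image and the invariants of $\pm1$, we find that the stalk is
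\[
H^\bullet(\BG_m,b^{\pm\kappa}e^{\pm b/2})[2n+1].
\]
It is one-dimensional and lies in degree $-2n$.
\end{proof}

\begin{prop}\label{geometric}
The category $\CC_\kappa$ satisfies \textup{(R1)--(R4)} with $q=-p$ and $S_\lambda=\IC_\lambda$. For $T$ of shape $\lambda$, the object $\IC_\lambda$ is a composition factor of $N_T$.
\end{prop}

\begin{proof}
(R1) follows from \S\ref{orbits} and Lemma~\ref{twist}, since $c(\lambda)$ is even. For generic $\gamma$ we have $[\IC_\gamma]=\Delta_\gamma$ by Lemma~\ref{twist}. So (R4) follows from Lemmas~\ref{deep} and~\ref{classE}.

For (R2), note that a composition factor with maximal support contributes nontrivially to the class in $\CK$. So the bound on the size follows from Lemma~\ref{top}. Passing to a generalized eigenspace of $\theta$ retains the $\Delta_\lambda$ with a given $c(\lambda)$. The boxes that can be added to a diagram have distinct contents. By Lemma~\ref{top} and induction, $[N_T]=\Delta_\lambda$ modulo terms of smaller size. Hence $\IC_\lambda$ is a composition factor of $N_T$.

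We turn to (R3). The diagrams of size at most two are $2\eps_1$, $\eps_1+\delta_1$, $\eps_1$ and $0$. The values of $c$ on them are $2,-2,0,0$. The first two occur once in $E\star E$, by Lemma~\ref{top}. It remains to check that
\[
\chi_{\eps_1}([E]^2)=0,\qquad\chi_0([E]^2)=1.
\]

Counting torus fixed points shows that $h^2$ vanishes when $\dim M=1$ and equals $2n$ when $M=0$. The same holds for $h'^2=\iota(h^2)$. Similarly $\chi_0(hh')=-2n$. So $\chi_0([E]^2)=2n+2n-4n+1=1$.

Now fix $(L,v)\in\BO_{\eps_1}$. The lattices $L'\sim L_0$ with $v\in M_{L'}$ form an affine line, and all of them except $L$ are adjacent to $L$. By the computation in Lemma~\ref{classE}, the canonical section maps this line isomorphically onto the fiber of $\Heis/L_0$ over $v$. So on this fiber $hh'$ is $-1$ away from the canonical point of $L$, and $0$ at that point. Thus $\chi_{\eps_1}(hh')=-1$, and $\chi_{\eps_1}([E]^2)=2\cdot(-1)+2=0$.

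Finally we compute the braiding over $\BO_{2\eps_1}$. Work over unordered pairs $\{x_1,x_2\}$. Near this orbit, the support of the family consists of the $(L,v)$ such that $M_L$ has length two and is generated by $v$. It is smooth over the base, and $(v\wedge tv)^{\otimes2}$ trivializes $\CD$ on it.

Off the diagonal, write $v=v_1+v_2$. There $E\boxtimes E$ is the rank one module defined by the section $(v_1\wedge v_2)^{\otimes2}$. The ratio of the two sections is the discriminant $(x_1-x_2)^2$. Exchanging the factors contributes a further sign, because $\dim\BO_{\eps_1}$ is odd. So the braiding is $-p^{\pm1}$. Its square is $p^{c(2\eps_1)}=p^2$, so it is $-p$.
\end{proof}

\subsection{The quantum supergroup satisfies the axioms}\label{check}

\begin{prop}\label{algebraic}
The category $\Rep_q$ satisfies \textup{(R1)--(R4)} for every $K\geq10$, with $S_\lambda=V_\lambda$. The braiding acts by $1$ on $\one\subset V\otimes V$. For $T$ of shape $\lambda$, the weights of $N_T$ of size $|\lambda|$ are at most $\lambda$ in the root order.
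\end{prop}

\begin{proof}
The highest weight $\lambda$ of a simple object lies in $\Lambda^+$, by (Q3). Suppose that $\lambda_j=\lambda_{j+2}$ and $\lambda_j+\lambda_{j+1}\neq0$ for some $j<2n$. Then $(\lambda,\alpha_j)\neq0$, so $\lambda-\alpha_j$ is a weight. Its reflection in $e_j-e_{j+2}$, or in $e_j$ if $j=2n-1$, is higher than $\lambda$. This is impossible, so $\lambda\in\Lambda^h$. A self-extension of $V_\lambda$ is split by lifting a highest weight vector.

The weights of $V^{\otimes r}$ have size at most $r$. Those of size $r$ form the module $(\BC^{n|n})^{\otimes r}$ over $U_q(\mathfrak{gl}(n|n))$. The braids act on it through the Hecke algebra, which is semisimple. The size $r$ part of $N_T$ is the image of Young's idempotent for $T$. Its character does not depend on $q$, so it is the hook Schur function of $\lambda$. The highest weight of this function for the mixed Borel subalgebra is $\lambda$ \cite[Chapters 2, 3]{cw}. This proves (R1), (R2) and the last assertion.

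By (Q1) and (Q2), the generalized $q^m$-eigenspace of $\theta$ on a module $Z$ accounts for exactly the terms $e^\lambda$ of $R\ch Z$ with $c(\lambda)=m$. The same is true of the classical Casimir. So the three eigenspaces in $V\otimes V$ have the characters of the traceless symmetric square, the exterior square and $\one$. They are simple, by the list of diagrams of size at most two. The braiding acts on the highest vector by $q$. It acts on $\one$ by a sign, which depends continuously on $q$ and is $1$ at $q=1$. This proves (R3).

Let $\gamma$ be generic. By Lemma~\ref{isolation}(a), the only term of $R\ch V_\gamma$ with exponent in $\Lambda^+$ is $e^\gamma$. The same is true for Kac's typical character
\[
\mathcal E_\gamma=R^{-1}\sum_{w\in W}(-1)^we^{w(\gamma+\rho)-\rho}.
\]
A nonzero $W$-invariant Laurent polynomial has its lexicographically highest exponent in $\Lambda^+$, and this term survives multiplication by $R$. Hence $\ch V_\gamma=\mathcal E_\gamma$. Since $A$ is $W$-stable, $\ch V\cdot\mathcal E_\gamma=\sum_{a\in A}\mathcal E_{\gamma+a}$. This is (R4).
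\end{proof}

\subsection{The skein relation}\label{skein}
Until the end of \S\ref{tangles}, $\CA$ is any category as in Theorem~\ref{recognition}. Let $\gamma$ be $s$-generic and $P=S_\gamma$. By (R4) and Lemma~\ref{isolation}(a),
\[
V^{\otimes s}\otimes P=\bigoplus_{(a_1,\dots,a_s)\in A^s}S_{\gamma+a_1+\dots+a_s}.
\]
We call the elements of $A^s$ \emph{paths}, and number the factors $V$ starting from $P$. Let $X_j$ be the double braiding of the $j$-th factor with everything before it. Let $\beta_j$ be the braiding of the factors $j$ and $j+1$. Then $X_{j+1}=\beta_jX_j\beta_j$.

Since $\theta_V=1$, the operator $X_j$ acts on a path by $q^m$, where $m$ is the increment of $c$ at the $j$-th step. So the $X_j$ separate the paths.

Put $x_a=q^{c(\gamma+a)-c(\gamma)}$. For $a=\pm e_j$, the exponent is within $2$ of $\pm2(-1)^{j-1}\gamma_j$. Moreover $x_ax_{-a}=q^{2(a,a)}$. Hence
\begin{equation}\label{nonres}
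x_a/x_b\notin\{1,q^2,q^{-2}\}\ \text{ if }a\neq b,\qquad x_ax_b\neq1\ \text{ unless }a=b=0.
\end{equation}

The three composition factors of $V\otimes V$ have different twists, so $V\otimes V$ is their direct sum. The braiding $\beta$ acts on them by $q$, $\pm q^{-1}$ and a sign $\epsilon$.

\begin{lem}\label{block}
Let $a\neq\pm b$. The matrix of $\beta$ on the paths $(a,b)$ and $(b,a)$ has nonzero off-diagonal entries. The eigenvalue of $\beta$ on $S_{\eps_1+\delta_1}$ is $-q^{-1}$.
\end{lem}

\begin{proof}
On these two paths $X_1=\on{diag}(x_a,x_b)$ and $X_2=\on{diag}(x_b,x_a)$. If $\beta$ were triangular, then $X_2=\beta X_1\beta$ would make $x_b/x_a$ the square of an eigenvalue of $\beta$. This contradicts \eqref{nonres}.

Comparing off-diagonal entries in $\beta X_1=X_2\beta^{-1}$ now gives $\det\beta=-1$. The summand $\one$ contributes only to paths with $a+b=0$, and $q^2\neq-1$. So $-1$ is the product of the eigenvalues on the other two summands.
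\end{proof}

Let $\wt\CA$ be the category of $\BZ/2$-graded objects of $\CA$, with the braiding of two odd objects multiplied by $\epsilon$. Double braidings are unchanged, so $\theta$ is still a twist. We place $V$ in odd degree, and suppress the degrees of the other objects. Until the end of \S\ref{tangles} we work in $\wt\CA$ and write $q$ for $\epsilon q$. This does not change $q^{c(\lambda)}$. Now $\beta$ has the eigenvalues $q$, $-q^{-1}$, $1$. Put $z=q-q^{-1}$.

\begin{lem}\label{kauffman}
There are morphisms $\ev\colon V\otimes V\to\one$ and $\coev\colon\one\to V\otimes V$ that make $V$ self-dual and satisfy
\[
\beta-\beta^{-1}=z(1-\coev\circ\ev),\quad\ev\circ\beta=\ev,\quad\beta\circ\coev=\coev,\quad\ev\circ\coev=1.
\]
\end{lem}

\begin{proof}
Let $i$ and $\pi$ be the inclusion of and the projection to the summand $\one$, with $\pi i=1$. Then $\beta-\beta^{-1}=z(1-i\pi)$. Consider the scalar endomorphisms
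\[
\zeta=(\pi\otimes1)(1\otimes i),\qquad\zeta'=(1\otimes\pi)(i\otimes1)
\]
of $V$. Naturality of the braiding gives $(\beta^{\pm1}\otimes1)(1\otimes\beta^{\pm1})(i\otimes1)=1\otimes i$. Since $\pi\beta=\pi$, we get $(\pi\otimes1)(1\otimes\beta^{\pm1})(i\otimes1)=\zeta$ for both signs. Subtracting gives $0=z(1-\zeta\zeta')$.

Put $\ev=\zeta^{-1}\pi$ and $\coev=i$. One zigzag identity holds by construction. The other zigzag is then a nonzero idempotent in $\End V=\BC$, so it is the identity as well.

With $U=\coev\circ\ev$ we have $\beta-\beta^{-1}=z(1-\zeta U)$. Rotating endomorphisms of $V\otimes V$ by one strand exchanges $\beta$ with $\beta^{-1}$, and $1$ with $U$. Adding the rotated relation to the original one gives $(1-\zeta)(1+U)=0$. Hence $\zeta=1$.
\end{proof}

Let $\CB$ be the additive Karoubi envelope of the skein category of unoriented framed tangles, with the relations of Lemma~\ref{kauffman}. Its $\Hom$ spaces are finite dimensional. By the presentation of the tangle category \cite{tu2}, we obtain a braided monoidal functor $F\colon\CB\to\wt\CA$. We denote the generating object of $\CB$ by $V$ as well.

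\subsection{Projective objects}\label{proj}
For generic $\gamma$, let $Q_\gamma\in\CB$ be the generalized $q^{c(\gamma)}$-eigenspace of the full twist on $V^{\otimes|\gamma|}$. By (R1), (R2) and Lemma~\ref{isolation}(a),
\begin{equation}\label{Q}
F(Q_\gamma)\simeq S_\gamma^{\oplus k}\quad\text{for some }k\geq1.
\end{equation}
In particular $P=S_\gamma$ has a dual $P^*$. Let $\ev'_P\colon P\otimes P^*\to\one$ be the braiding followed by the evaluation. It is an epimorphism.

\begin{lem}\label{projective}
\textup{(a)} For any object $Z$ and sufficiently generic $\gamma$, the object $Z\otimes S_\gamma$ is a direct sum of $1$-generic simple objects.

\textup{(b)} If $\lambda$ and $\gamma$ are $1$-generic and $P=S_\gamma$, then $1\otimes\ev'_P\colon S_\lambda\otimes P\otimes P^*\to S_\lambda$ has a section.

\textup{(c)} Fix a $1$-generic $\lambda$. The objects $V^{\otimes r}\otimes S_\lambda$ are projective, and every object of $\wt\CA$ is a quotient of a direct sum of them.
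\end{lem}

\begin{proof}
(a) By (R2), each composition factor of $Z$ is a subquotient of some $V^{\otimes r}$, up to degree. So all composition factors of $Z\otimes S_\gamma$ are $1$-generic. There are no extensions between them, by (R1) and Lemma~\ref{isolation}(a).

(b) For $Z\otimes P$ in place of $S_\lambda$, a section is provided by the zigzag identity. The property passes to direct summands. By Lemma~\ref{isolation}(b), $S_\lambda$ is a summand of some $V^{\otimes r}\otimes P$. Both degrees occur, because $0\in A$.

(c) Let $Z\to S_\lambda$ be an epimorphism. By (a) it splits after tensoring with a sufficiently generic $P$. Hence $1\otimes\ev'_P\colon S_\lambda\otimes P\otimes P^*\to S_\lambda$ lifts to $Z$. Composing the lift with the section from (b) splits $Z\to S_\lambda$. So $S_\lambda$ is projective, and so is its product with any object that has a dual.

Any object $Z$ is a quotient of $Z\otimes P\otimes P^*$. Here $Z\otimes P$ is a sum of $1$-generic simple objects, and $P^*$ is a summand of a tensor power of $V$. As in (b), this makes $Z\otimes P\otimes P^*$ a summand of a sum of objects $V^{\otimes r}\otimes S_\lambda$.
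\end{proof}

\subsection{Tangles around a generic object}\label{tangles}
By a \emph{pole tangle} we mean a linear combination of tangles in the complement of a vertical line, the pole. Such tangles are generated by $\CB$ and by the winding $X_1^{\pm1}$ of a strand around the pole.

For any object $P$, a pole tangle $T$ defines a morphism $T(P)\colon V^{\otimes s}\otimes P\to V^{\otimes s'}\otimes P$, natural in $P$. This makes sense in $\CB$ as well as in $\wt\CA$.

The closed pole tangles form the Kauffman skein algebra of the annulus. By Turaev's theorem \cite{tu1} (see also \cite{gh}), this algebra is generated by the elements $\omega_m=(\ev\otimes1)X_1^m(\coev\otimes1)$, $m\in\BZ$.

\begin{lem}\label{pole}
Let $P=S_\gamma$, with $\gamma$ sufficiently generic in terms of $s$ and $s'$.

\textup{(a)} Every morphism $V^{\otimes s}\otimes P\to V^{\otimes s'}\otimes P$ in $\wt\CA$ has the form $T(P)$.

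\textup{(b)} The scalars $\omega_m(P)$ depend only on $q$, $\gamma$ and $m$, and not on $\CA$.
\end{lem}

\begin{proof}
(a) For degree reasons we may assume that $s+s'$ is even. Bending strands, we may assume that $s=s'$. The projector to each path is a polynomial in the $X_j$. So it suffices to connect any two paths with the same endpoint by nonzero matrix entries of pole tangles.

By Lemma~\ref{block}, we can transpose two consecutive steps $a\neq\pm b$. Under duality, $\coev\otimes1_P$ and $\ev\otimes1_P$ correspond to the identity of $V\otimes P$. So all their components along the paths $(a,-a)$, including $(0,0)$, are nonzero. Hence $U=\coev\circ\ev$ lets us replace consecutive steps $(a,-a)$ by any $(b,-b)$. These moves connect any two sequences in $A^s$ with the same sum.

(b) On the paths $(a,-a)$ we have $X_1=\on{diag}(x_a)$, $X_2=X_1^{-1}$ and $U_{ab}=y_ay'_b$, with all $y_a\neq0$. Put $d_a=U_{aa}$, so that $\omega_m(P)=\sum_ad_ax_a^m$. The relation $\beta X_1=X_1^{-1}\beta^{-1}$ and the skein relation give
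\[
\beta_{ab}(x_ax_b-1)=z(U_{ab}-\delta_{ab}).
\]
For $a=b=0$ this says that $d_0=1$. For $a\neq0$, the relation $\beta y=y$ becomes
\[
\sum_{b\in A}\frac{z\,d_b}{x_ax_b-1}=1+\frac z{x_a^2-1}.
\]
By \eqref{nonres}, the Cauchy matrix $\big(1/(x_ax_b-1)\big)_{a,b\neq0}$ is invertible. So these equations determine the $d_b$.
\end{proof}

\begin{prop}\label{full}
Let $Z,Z'\in\CB$, and let $F(Z)$ be projective. Then $\Hom(Z,Z')\to\Hom(FZ,FZ')$ is surjective.
\end{prop}

\begin{proof}
Let $P=S_\gamma$ be sufficiently generic. For $f\colon FZ\otimes P\to FZ'\otimes P$, define the partial trace
\[
\on{tr}_Pf=(1\otimes\ev'_P)(f\otimes1)(1\otimes\coev_P).
\]
Since $FZ$ is projective, $1\otimes\ev'_P$ has a section. By duality this section is an element $\psi\in\End(FZ\otimes P)$ with $\on{tr}_P\psi=1$.

Let $\phi\colon FZ\to FZ'$. By Lemma~\ref{pole}(a), $(\phi\otimes1)\psi=T(P)$ for a pole tangle $T$. Hence $\phi=\on{tr}_PT(P)$. Now color the pole by $Q_\gamma$ instead. By \eqref{Q} and naturality in the pole,
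\[
F\big(\on{tr}_{Q_\gamma}T(Q_\gamma)\big)=k\on{tr}_PT(P)=k\phi.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{recognition}}\label{comparison}
Put $\CA_1=\CA$ and $\CA_2=\Rep_{\epsilon q}$. By Proposition~\ref{algebraic}, the sign of \S\ref{skein} for $\CA_2$ is $1$. So we have functors $F_i\colon\CB\to\wt\CA_i$ defined on the same skein category.

We claim that they have the same kernel. Bending strands, it suffices to consider $f\colon\one\to V^{\otimes2s}$. Suppose, say, that $F_1(f)=0$ and $F_2(f)\neq0$. Let $P=S_\gamma$ be sufficiently generic. In $\wt\CA_2$, the morphism $F_2(f)\otimes1_P$ embeds $P$ into a semisimple object. By Lemma~\ref{pole}(a) it has a left inverse $T(P)$. The closed pole tangle $T\circ(f\otimes1)$ therefore acts on $S_\gamma$ by $1$ in $\wt\CA_2$ and by $0$ in $\wt\CA_1$. This contradicts Turaev's theorem and Lemma~\ref{pole}(b).

Fix a $1$-generic $\lambda$. Let $\mathcal P$ be the additive Karoubi envelope of the objects $V^{\otimes r}\otimes Q_\lambda$ in the quotient of $\CB$ by the common kernel. It is closed under tensor products. By Lemma~\ref{projective}(c) and Proposition~\ref{full}, each $F_i$ identifies $\mathcal P$ with the category of projective objects of $\wt\CA_i$. These identifications respect tensor products, associativity, braiding, twist and degree.

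An abelian category with enough projectives is the category of finitely presented functors on them. Right exact functors and their natural transformations are determined by their restrictions to projectives. So we obtain a braided monoidal equivalence $\wt\CA_1\simeq\wt\CA_2$ that preserves twist and degree. Tensoring a projective presentation of $\one$ with $V$ shows that it takes $V$ to $V$.

The odd copy of $\one$ goes to an invertible odd object. A one-dimensional module has a $W$-invariant weight, so this object is again the odd copy of $\one$. Comparing the self-braidings gives $\epsilon=1$. Restricting to even objects, we obtain the required equivalence $\CA\simeq\Rep_q$. \qed

\subsection{Proof of Theorem \ref{main}}\label{end}
Part (a) follows from Propositions~\ref{braided} and~\ref{geometric} and Theorem~\ref{recognition}.

For (b), write $\Xi(\IC_\lambda)=V_{\pi(\lambda)}$. By (R2), the size of $\lambda$ is the least $r$ such that $S_\lambda$ occurs in $V^{\otimes r}$. So $\pi$ permutes the finite set of diagrams of each size. The functor $\Xi$ preserves $V$ and $\theta$, hence also the objects $N_T$. Propositions~\ref{geometric} and~\ref{algebraic} now give $\pi(\lambda)\leq\lambda$ for every $\lambda$. Therefore $\pi$ is the identity.

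For (c), the category $\CC_\kappa$ has enough projectives. So it suffices to show that $\Hom_{D_\kappa}(Z,\CF[i])=0$ for $i>0$, $Z$ projective and $\CF\in\CC_\kappa$. By Lemma~\ref{projective}(c) and the self-duality of $E$, we may assume that $Z=\IC_\lambda$ with $\lambda$ being $1$-generic.

First, $\Hom_{D_\kappa}(\IC_\gamma,\IC_{\gamma'}[i])=0$ for generic $\gamma,\gamma'$ and $i>0$. For $\gamma\neq\gamma'$, this holds because $\theta$ has different eigenvalues on the two objects. For $\gamma=\gamma'$, it holds because $\IC_\gamma$ is clean and the stabilizer is pro-unipotent (Lemmas~\ref{twist} and~\ref{relevant}).

Now let $\xi\colon\IC_\lambda\to\CF[i]$, and let $P=\IC_\gamma$ be sufficiently generic. By Lemma~\ref{projective}(a), $\xi\star1_P=0$. Let $s$ be the section of Lemma~\ref{projective}(b). Then
\[
\xi=(1\star\ev'_P)\circ(\xi\star1_P\star1_{P^*})\circ s=0.
\]
This completes the proof. \qed

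\section{Complements}

\subsection{Stalks and Ext groups}
The base point of $Y$ is fixed by $G(\bO)$. So parts (b) and (c) of Theorem~\ref{main} give
\[
\on{Ext}^\bullet_{\Rep_q}(\one,V_\lambda)\simeq H^\bullet_G(i_0^!\IC_\lambda),
\]
where $i_0$ is the embedding of this point. Thus the cohomology of the quantum supergroup with coefficients in an irreducible module is computed by a costalk. For example, Lemma~\ref{classE} and duality show that $\on{Ext}^\bullet(\one,V_{\eps_1})$ is a free module of rank one over $H_G^\bullet(\mathrm{pt})$, generated in degree $2n$.

\subsection{The remaining cases}
We have treated the case that \cite{bft2} calls central. The conjectures of that paper for $\SOSp(2k+1|2n)$ with $k\neq n$ and for $G(3)$ involve additional Whittaker conditions, and are not proved here. Nor do we treat roots of unity, where $\theta$ no longer separates the generic weights.

\end{document}
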